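\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Kb}{\overline K}
\newcommand{\tp}{\mathrm T}

\title{Degeneracy loci, algebraic groups, and isomorphism of\\ $p$-groups of bounded genus in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas isomorphism test, polynomial in $\log|G|$, for groups $G$ of odd prime exponent, class $2$, and bounded genus over arbitrary finite fields. It extends to groups of class $2$ and any odd prime power exponent whose commutator subgroups are elementary abelian of bounded rank, and it also computes $|\Aut(G)|$. Previous tests of this complexity stopped at genus $2$, beyond which the classification problem is wild. We further show that isomorphism of $3$-tensors with one bounded side is decidable in polynomial time, with randomization over finite fields and deterministically over the complex numbers.
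\end{abstract}

\tableofcontents

\section{Introduction and main results}

Qiao and Zhang \cite{QZ} recently showed that isomorphism of finite groups can be tested in time polynomial in the group order. A $p$-group $G$ of class $2$, however, is usually given by a presentation whose length is polynomial in $\log|G|$. Measured against this length, efficient tests are known only for special families. A natural parameter is the \emph{genus}, which is roughly the dimension of the commutator subgroup over the largest field of definition of the commutator map. Brooksbank, Maglione, and Wilson \cite{BMW} treated genus $2$ by means of the classification of pairs of alternating forms. No such classification is available in genus $3$, where the problem is wild \cite{BDLST}.

In this paper we obtain a polynomial-time test for every fixed genus. No classification is used. We realize the admissible maps between two commutator subgroups as a coset of an algebraic group of bounded dimension, cut out by rank conditions on matrices of polynomials, and we compute with the rational points of this coset. Our main result is the following; see Section~\ref{sub:genus} for the terminology.

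\begin{theorem}\label{th:groups}
There are an absolute constant $c$ and a Las Vegas algorithm with the following property. Let $p$ be an odd prime and let $G_1,G_2$ be $p$-groups of class at most $2$ with elementary abelian commutator subgroups. Let $g\geq1$ and assume that either
\begin{enumerate}
\item[$(a)$] $|G_1'|\leq p^g$, or
\item[$(b)$] $G_1$ has exponent $p$, reduced centroid, and genus at most $g$.
\end{enumerate}
Then the algorithm decides whether $G_1\cong G_2$, constructs an isomorphism if one exists, and computes $|\Aut(G_1)|$, in expected time
\[(\log|G_1|+\log|G_2|)^{O(g^c)}.\]
\end{theorem}

\noindent
The prime $p$ is part of the input. There is no bound on the number of generators, nor on the exponent in $(a)$, nor on the rank of $G_1'$ in $(b)$. By a Las Vegas algorithm we mean a randomized algorithm whose answer, positive or negative, is always correct.

\subsection{Groups and their genus}\label{sub:genus}
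A group $G$ as in Theorem~\ref{th:groups} is specified as follows. We are given a basis $y_1,\dots,y_r$ of $G'$ and elements $x_1,\dots,x_n$ whose images form a basis of $G/G'$, with orders $p^{e_1},\dots,p^{e_n}$. We are also given the elements $x_i^{p^{e_i}}$ and $[x_i,x_j]$ as words in $y_1,\dots,y_r$, with exponents written in binary.

Put $V=G/\mathrm Z(G)$ and $W=G'$, and let $b:V\times V\to W$ be the commutator map. The \emph{centroid} of $G$ is the commutative ring
\[C=\{(\theta_V,\theta_W)\in\End(V)\times\End(W)\mid b(\theta_Vu,v)=\theta_Wb(u,v)\text{ for all }u,v\in V\}.\]
Following \cite{BMW}, the \emph{genus} of $G$ is the least number of generators of the $C$-module $W$. The centroid is \emph{reduced} if it is a product of fields. The basic example for Theorem~\ref{th:groups}$(b)$ is thus a group defined by $g$ alternating forms over a large field $\F_q$, with centroid $\F_q$.

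\subsection{Systems of bilinear forms}
Two tuples $A,B\in\Mat_n(K)^m$ are \emph{congruent} over the field $K$ if there is $P\in\GL_n(K)$ with $A_i=PB_iP^\tp$ for all $i$. Let $\rho:\GL_g\to\GL_m$ be a homomorphism of algebraic groups, and define the tuple $h\cdot B$ by $(h\cdot B)_i=\sum_j\rho(h)_{ij}B_j$. Theorem~\ref{th:groups} is derived from the next result.

\begin{theorem}\label{th:forms}
Let $K=\F_q$ with $q$ odd, let $A,B\in\Mat_n(K)^m$, and let $N\geq\max\{n,m,g,3\}$. Assume that the entries of $\rho(h)$ are given as polynomials over $K$, of degree at most $N$, in the entries of $h$ and $\det(h)^{-1}$. There is a Las Vegas algorithm that counts the pairs $(P,h)\in\GL_n(K)\times\GL_g(K)$ with
\begin{equation}\label{eq:main}
A_i=P\,(h\cdot B)_i\,P^\tp\qquad(1\leq i\leq m)
\end{equation}
and constructs one if there is any. Its expected running time is $N^{O(g^c)}(\log q)^{O(1)}$.
\end{theorem}

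\noindent
For $m=g$ and $\rho=\mathrm{id}$, this is the pseudo-isometry problem. For symmetric matrices it is the equivalence problem for quadratic maps $K^n\to K^g$.

The proof has a geometric and an arithmetic part. We first find equations, of degree polynomial in $N$ for fixed $g$, for the set $Z$ of all $h$ such that \eqref{eq:main} is solvable over $\Kb$. A $K$-point of $Z$ need not give a solution over $K$. For example, $hI_3$ is congruent to $I_3$ over $K$ only if $h\in K^\times$ is a square. In general the number of independent obstructions of this kind grows with $n$. We show, however, that along a connected component of $Z$ they take at most $2^g$ values, all of which are reached using a single maximal torus. This leaves a short list of candidates for $h$.

\subsection{Tensors and algebras}
The geometric part of the argument works in every characteristic.

\begin{theorem}\label{th:tensors}
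Let $A,B\in K^{n_1}\otimes K^{n_2}\otimes K^g$ and $N=\max\{n_1,n_2,g,3\}$.
\begin{enumerate}
\item[$(1)$] Let $K=\F_q$, with $q$ any prime power. A Las Vegas algorithm decides whether $A$ and $B$ are in the same orbit of $\GL_{n_1}(K)\times\GL_{n_2}(K)\times\GL_g(K)$, and if so finds an element taking $B$ to $A$, in expected time $N^{O(g^c)}(\log q)^{O(1)}$.
\item[$(2)$] Let $K=\Q(\sqrt{-1})$, and let the input have bit length $L$. A deterministic algorithm decides whether $A$ and $B$ are in the same orbit of $\GL_{n_1}(\mathbb C)\times\GL_{n_2}(\mathbb C)\times\GL_g(\mathbb C)$ in time $N^{O(g^c)}L^{O(1)}$.
\end{enumerate}
\end{theorem}

\noindent
In the language of quantum information, $(2)$ decides SLOCC equivalence of tripartite states in which one party has bounded dimension.

For a ring $R$, not necessarily associative or unital, let $R^2$ be the additive subgroup generated by all products. Rings and algebras are given by additive bases and structure constants.

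\begin{corollary}\label{cor:rings}
Let $p$ be odd. Let $R,R'$ be either rings of $p$-power order, in which case put $K=\F_p$, or finite-dimensional algebras over a finite field $K$ of characteristic $p$. Assume that $pR^2=0$ and $\dim_KR^2\leq g$. A Las Vegas algorithm decides whether $R\cong R'$, constructs an isomorphism if one exists, and computes $|\Aut(R)|$, in expected time $(\log|R|+\log|R'|)^{O(g^c)}$. For algebras, all maps are understood to be $K$-linear.
\end{corollary}

\noindent
This covers all Lie algebras over $K$, nilpotent or not, whose derived subalgebras have bounded dimension.

\subsection{Context and related research}

\subsubsection{Isomorphism tests for groups}
The closest earlier work is \cite{BMW}. Its main theorem gives a polynomial-time isoclinism test, for quotients of permutation groups of exponent-$p$ class $2$, when $|G'|\leq p^2$. For exponent $p$ this is an isomorphism test. For genus $2$ over larger fields, autoclinism groups are constructed there in polynomial time provided that either the field or the number of pairwise isoclinic central factors is bounded \cite[Thm.~7.4]{BMW}. Lewis and Wilson \cite{LW} treat quotients of Heisenberg groups. Maglione and Stanojkovski \cite{MS} treat a family of groups of genus $3$ and order $q^9$ attached to elliptic curves.

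Ivanyos and Qiao \cite{IQ} test congruence of tuples in polynomial time, and we use their algorithm as a subroutine. Running it for every $h\in\GL_g(\F_q)$ solves \eqref{eq:main} at the cost of a factor $q^{g^2}$. The tensor algorithm of \cite{QZ} takes time $q^{O(n_1+n_2+g)}$. For fixed $g$ both bounds are exponential in the input length. To our knowledge no polynomial-time test was known for all groups of exponent $p$ and class $2$ with $|G'|=p^3$.

\subsubsection{Pencils and polynomial systems}
For $g=2$, the SLOCC problem was solved by Chitambar, Miller, and Shi \cite{CMS}, and the equivalence problem for quadratic maps by Pl\^ut, Fouque, and Macario-Rat \cite{PFM}. Both rely on normal forms of pencils. Polynomial-time algorithms for varieties in a bounded number of variables go back to Chistov and Grigoriev; see \cite{Chistov}, and \cite{HW} for rational points. The methods of Section~\ref{sec:var} are standard. We include proofs because we need singly exponential bounds and answers that are always correct.

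\subsubsection{Limitations}
Some hypothesis on the centroid in Theorem~\ref{th:groups}$(b)$ is to be expected. The Heisenberg group over a commutative unital $\F_p$-algebra $C$ has genus $1$ and centroid $C$, and graph isomorphism reduces to isomorphism of such algebras \cite{AS}. We compute the order of $\Aut(G)$ but not generators; already for $|G|=p$ these would be certified generators of $\F_p^\times$. We do not treat $2$-groups, and we have not tried to optimize $c$.

\subsection{Organization and notation}
Section~\ref{sec:var} provides algorithms for varieties, which Section~\ref{sec:alg} applies to algebraic groups and their cosets. In Section~\ref{sec:loci} we construct the coset $Z$ and study its arithmetic. The results stated above are proved in Section~\ref{sec:pfs}.

Unless stated otherwise, $K=\F_q$, and $\sigma$ is the $q$-power Frobenius map. Varieties and algebraic groups are reduced and are identified with their $\Kb$-points. We regard $\GL_g$ as a closed subset of $\A^{g^2+1}$ via $h\mapsto(h,\det(h)^{-1})$. The identity component of a group $H$ is $H^\circ$. For standard facts on algebraic groups, including Lang's theorem, we refer to \cite{Borel}.

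A number is \emph{small} if it is at most $N^{O(g^c)}$ for an absolute constant $c$. A computation is \emph{efficient} if it is Las Vegas and its expected running time is a small multiple of $(\log q)^{O(1)}$. Our subroutines are nested to a bounded depth, so a single constant $c$ serves throughout. We say that $q$ is \emph{large} if it exceeds a suitable small bound.

\section{Varieties in few variables}\label{sec:var}

We work in affine spaces $\A^\ell$ with $\ell=O(g^2)$, over $K$ or an extension of small degree. The $\ell$-th power of a small number is small, so a polynomial of small degree has a small number of coefficients. A closed set is \emph{given} if we have a small number of defining equations of small degree. Constructing finite fields and factoring univariate polynomials over them take Las Vegas polynomial time \cite{GG}.

The degree of a closed set is the sum of the degrees of its irreducible components. We use the following two facts.
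\begin{enumerate}
\item[(B)] (\cite{Heintz}, \cite[Prop.~2.3]{HS}.) A closed set $X\subseteq\A^\ell$ defined by equations of degree at most $d$ has degree at most $d^\ell$. Conversely, $X$ is the zero set of polynomials of degree at most $\deg X$. One has $\deg(X\cap X')\leq\deg X\cdot\deg X'$, and the closure of a linear projection of $X$ has degree at most $\deg X$. At most $q^{\dim X}\deg X$ points of $X$ have all their coordinates in $\F_q$.
\item[(N)] (\cite{Kollar}.) Let $f_1,\dots,f_a$ have degree at most $d$, where $d\geq3$, and let $F$ vanish on their common zeros. Then $F^e=\sum c_if_i$ with $e\leq d^\ell$ and $\deg(c_if_i)\leq(1+\deg F)d^\ell$.
\end{enumerate}

\begin{lemma}\label{lem:elim}
Let $X=X_1\setminus X_2$, where $X_1,X_2\subseteq\A^\ell$ are given closed sets, and let $\pi$ be a coordinate projection. One can efficiently compute equations of small degree for the closure of $\pi(X)$. One can efficiently decide whether $X$ is empty or finite, and list its points if it is finite.
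\end{lemma}

\begin{proof}
Let $f_1,\dots,f_a$ define $X_1$ and let $u_1,\dots,u_b$ define $X_2$. Then $X$ is the union of the projections of the zero sets of the ideals $\mathfrak a_j=(f_1,\dots,f_a,1-yu_j)$, where $y$ is a new variable. By (B), the closure of $\pi(X)$ is cut out by polynomials $F$ of degree at most a small number $\Delta$. By (N), there are small numbers $e$ and $d$, known in advance, such that each $F^e$ is, for every $j$, a combination of the generators of $\mathfrak a_j$ with coefficients of degree at most $d$.

Consider all polynomials of degree at most $e\Delta$ in the image coordinates that have such a representation for every $j$. They form a vector space, which is defined over the ground field and is found by linear algebra. Its elements vanish on $\pi(X)$, and over $\Kb$ it contains the $F^e$. Hence it cuts out the closure of $\pi(X)$.

Projecting to each coordinate decides emptiness and finiteness. A finite $X$ has small cardinality and is Galois stable, so each of its points lies over an extension of small degree. In each such extension we find the roots of the $\ell$ univariate equations and test all combinations of them.
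\end{proof}

\begin{lemma}\label{lem:rank}
Let $M$ be a matrix of small size whose entries are polynomials of small degree. For each $r$ one can efficiently compute equations of small degree for the degeneracy locus $\{x\mid\rk M(x)\leq r\}$.
\end{lemma}

\begin{proof}
Let $M'=\left(\begin{smallmatrix}0&M\\M^\tp&0\end{smallmatrix}\right)$, of size $d$ say, and let $t$ be a new variable. By a theorem of Mulmuley \cite{Mulmuley}, valid over every field, the characteristic polynomial of $\mathrm{diag}(1,t,\dots,t^{d-1})M'(x)$ vanishes at $0$ to order exactly $d-2\rk M(x)$. Compute this polynomial symbolically by a division-free algorithm \cite{Berkowitz}. Its coefficients in degrees below $d-2r$, expanded in powers of $t$, yield the equations.
\end{proof}

\begin{lemma}\label{lem:fibres}
Let $X\subseteq\A^\ell$ be closed of pure dimension $r$, and let $\pi:X\to\A^r$ be a coordinate projection. There is a nonzero polynomial $w$ on $\A^r$, of degree at most $\ell\deg X$, with the following property. If $w(a)\neq0$, then $\pi^{-1}(a)$ is finite and meets every irreducible component of $X$ on which $\pi$ is dominant.
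\end{lemma}

\begin{proof}
By taking products we may assume that $X$ is irreducible. If $\pi$ is not dominant, let $w$ be a nonzero polynomial of degree at most $\deg X$ that vanishes on the image. If $\pi$ is dominant, then each further coordinate $x_j$ satisfies, together with the $r$ chosen ones, an equation of degree at most $\deg X$ that involves $x_j$. Let $w$ be the product of the leading coefficients of these equations with respect to the $x_j$. Over $\{w\neq0\}$ the map $\pi$ is finite and dominant, hence surjective.
\end{proof}

\section{Rational points of algebraic groups and their cosets}\label{sec:alg}

In this section $H\leq\GL_g$ is a closed subgroup given by equations over $K$, and $q$ is large. The equations need not generate a radical ideal. The dimension of $H$ is computed by applying Lemma~\ref{lem:elim} to all $2^\ell$ coordinate projections.

We recall a formula for the order of $H^\circ(K)$. Let $T$ be a maximal torus of $H^\circ$ defined over $K$, with character group $X(T)$ and Weyl group $\mathcal W$. Frobenius acts on $X(T)\otimes\Q$ as $q\varphi$, where $\varphi$ has finite order. Then
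\begin{equation}\label{eq:order}
|H^\circ(K)|=q^{\dim H-\dim T}\,|\mathcal W|\,\Big(\sum_{w\in\mathcal W}\det(q-w\varphi)^{-1}\Big)^{-1}.
\end{equation}
For reductive groups this is Steinberg's count of the $\sigma$-stable maximal tori, sorted by conjugacy class \cite[\S\S~3.3--3.4]{Carter}. The unipotent radical $R_u$ contributes a factor $q^{\dim R_u}$ to both sides. The formula is unchanged if $\varphi$ is replaced by its inverse. As $\det(q-w\varphi)\geq(q-1)^{\dim T}$, it implies
\begin{equation}\label{eq:lower}
|H^\circ(K)|\geq(q-1)^{\dim H}.
\end{equation}

\subsection{Components}

\begin{lemma}\label{lem:identity}
One can efficiently compute equations of small degree for $H^\circ$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal generated by the given equations and $\mathfrak m$ the maximal ideal of the identity. Let $\Delta$ be a small bound both for $\deg H$ and for the exponent $e$ in (N). Put $k=\Delta^3+1$ and
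\[\mathcal J=\{f\in\mathfrak a+\mathfrak m^k\mid\deg f\leq\Delta^2\}.\]
This space is computed by linear algebra modulo $\mathfrak m^k$, and its formation commutes with field extension. We claim that its zero set is $H^\circ$.

By (B) there is a polynomial $u$ that vanishes on $H\setminus H^\circ$ but not at $1$. If $f$ has degree at most $\Delta$ and vanishes on $H^\circ$, then $(uf)^\Delta\in\mathfrak a$ by (N). Since $u$ is a unit modulo $\mathfrak m^k$, we get $f^\Delta\in\mathcal J\otimes\Kb$. Such polynomials $f$ cut out $H^\circ$, so the zero set of $\mathcal J$ lies in $H^\circ$.

Conversely, suppose that $f\in\mathcal J$ does not vanish on $H^\circ$. Then $\dim H>0$, as $f(1)=0$. Cutting $H^\circ$ with general hyperplanes through $1$, we obtain an irreducible curve through $1$, of degree at most $\Delta$, on which $f$ is not zero. In the local ring of this curve at $1$, the function $f$ lies in the $k$-th power of the maximal ideal. So the curve meets $\{f=0\}$ at $1$ with multiplicity at least $k>\Delta\deg f$. This contradicts B\'ezout's theorem.
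\end{proof}

\begin{lemma}\label{lem:sample}
Let $Y$ be a left coset of $H^\circ$ given by equations over $K$, and let $u$ be a polynomial of small degree that does not vanish identically on $Y$. One can efficiently find $y\in Y(K)$ with $u(y)\neq0$.
\end{lemma}

\begin{proof}
Let $r=\dim Y$; we may assume $r\geq1$. Use Lemma~\ref{lem:elim} to find a dominant coordinate projection $\pi:Y\to\A^r$. Choose $a\in K^r$ uniformly at random. If $\pi^{-1}(a)$ is finite, list it and look for a suitable point. Repeat until one is found.

To bound the number of trials, let $w$ be as in Lemma~\ref{lem:fibres}. By Lang's theorem and \eqref{eq:lower}, we have $|Y(K)|=|H^\circ(K)|\geq(q-1)^r$. By (B), the number of points of $Y(K)$ at which $u\cdot(w\circ\pi)$ vanishes is at most a small multiple of $q^{r-1}$. Since $q$ is large, at least $q^r/2$ points remain. They lie in finite fibres, each of size at most $\deg Y$. Hence a trial succeeds with probability at least $1/(2\deg Y)$.
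\end{proof}

\begin{proposition}\label{prop:reps}
Let $Z$ be given by equations over $K$, and assume that it is empty or a left coset of $H$. One can efficiently compute a small number of points $z_1,\dots,z_a\in Z(K)$ such that
\[Z(K)=z_1H^\circ(K)\sqcup\dots\sqcup z_aH^\circ(K).\]
\end{proposition}

\begin{proof}
Let $r=\dim H$ and choose $\Sigma\subseteq K$ of small size greater than $\ell\deg Z$. For each coordinate projection $Z\to\A^r$, list the points of all finite fibres over $\Sigma^r$. Each component of $Z$ dominates $\A^r$ under one of these projections, and the polynomial $w$ of Lemma~\ref{lem:fibres} cannot vanish on all of $\Sigma^r$. So the list meets every component.

Let $z$ be a listed point, defined over an extension $K'$. If $z^{-1}\sigma(z)\notin H^\circ$, then $zH^\circ$ is not $\sigma$-stable and has no $K$-point. Otherwise, translate the equations of $H^\circ$ by $z$ and expand their coefficients in a $K$-basis of $K'$. This gives equations for $zH^\circ$ over $K$, and Lemma~\ref{lem:sample} supplies a $K$-point. Finally, remove repetitions by testing whether $z_i^{-1}z_j\in H^\circ$.
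\end{proof}

\subsection{Maximal tori}

\begin{proposition}\label{prop:torus}
One can efficiently compute
\begin{enumerate}
\item[$(1)$] elements $t_1,\dots,t_k\in H^\circ(K)$, with $k\leq g$, such that $\langle t_1,\dots,t_k\rangle$ contains the Sylow $2$-subgroup of $T(K)$ for some maximal torus $T$ of $H^\circ$ defined over $K$;
\item[$(2)$] the number $|H^\circ(K)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write the characteristic polynomial of the map $X\mapsto hX-Xh$ on $\Mat_g$ as $\sum_jc_j(h)x^j$. Its order of vanishing at $0$ is the sum of the squares of the algebraic multiplicities of the eigenvalues of $h$. By Lemma~\ref{lem:elim}, find the least $j$ such that $c_j$ is not identically zero on $H^\circ$. By Lemma~\ref{lem:sample}, find $h\in H^\circ(K)$ with $c_j(h)\neq0$. As $q\geq g$, the element $t=h^{q^{g!}}$ is the semisimple part of $h$.

Let $T$ be a maximal torus of $H^\circ$ containing $t$. The eigenspaces $U_1,\dots,U_s$ of $t$ on $\Kb^g$ are sums of weight spaces of $T$. The eigenspaces of a general element of $T$ are the weight spaces themselves. By the minimality of $j$, therefore, the $U_i$ are the weight spaces. Hence $T$ lies in the diagonalizable group
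\[D=H^\circ\cap\Kb[t]^\times=\{x\in H^\circ\mid x\text{ acts as a scalar }x_i\text{ on each }U_i\}.\]
By maximality $T=D^\circ$. In particular, $T$ is defined over $K$.

$(1)$: The algebra $K[t]$ is a product of at most $g$ finite fields. So the Sylow $2$-subgroup $\mathcal P$ of $K[t]^\times$ is a product of at most $g$ cyclic groups. It is trivial if $q$ is even; if $q$ is odd, generators are obtained from nonsquares in these fields. We represent the elements of $\mathcal P$ by exponent vectors and compute $\mathcal P\cap H^\circ$, which contains the Sylow $2$-subgroup of $T(K)$.

Start with $\mathcal Q=1$. If $\mathcal Q<\mathcal P\cap H^\circ$, then some element of order $2$ in $\mathcal P/\mathcal Q$ is represented by an element of $H^\circ$. There are fewer than $2^g$ elements of order $2$, and we test a representative of each. If one lies in $H^\circ$, we adjoin it to $\mathcal Q$ and repeat. After at most $g\log_2q$ rounds we have $\mathcal Q=\mathcal P\cap H^\circ$. A Smith normal form yields at most $g$ generators.

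$(2)$: We determine the data in \eqref{eq:order}, working over a splitting field of $t$. We have $X(T)\otimes\Q=(\Z^s/\Lambda)\otimes\Q$, where $\Lambda$ consists of the $a\in\Z^s$ with $x_1^{a_1}\cdots x_s^{a_s}=1$ on $D$. The equations of $H^\circ$ restrict to Laurent polynomials in $x_1,\dots,x_s$ that define $D$ and have small exponents. Let $\Lambda_0$ be generated by those elements of $\Lambda$ that are differences of two exponent vectors occurring in these polynomials.

Distinct characters of $D$ are linearly independent. So, in each of the polynomials, the coefficients in any one class of exponents modulo $\Lambda$ sum to zero. The polynomials therefore vanish on the subgroup defined by $\Lambda_0$. This subgroup is thus $D$, whence $\Lambda_0\otimes\Q=\Lambda\otimes\Q$. We compute $\Lambda_0$ by testing each difference with Lemma~\ref{lem:elim}.

An element of $H^\circ$ normalizes $T$ if and only if it permutes the $U_i$, and it centralizes $T$ if and only if it stabilizes each of them. So $\mathcal W$ is the group of permutations $\tau$ for which
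\[\{x\in H^\circ\mid xU_i\subseteq U_{\tau(i)}\text{ for all }i\}\]
is nonempty. We test all $s!$ permutations by Lemma~\ref{lem:elim}. Finally, $\varphi^{\pm1}$ is induced by the permutation of the $U_i$ under $\sigma$.
\end{proof}

\section{Degeneracy loci and congruence}\label{sec:loci}

\subsection{Equivalence of tuples}
We view an $m$-tuple of $n_1\times n_2$ matrices as a representation of the Kronecker quiver with $m$ arrows. Thus
\[\Hom(A,B)=\{(X,Y)\in\Mat_{n_1}\times\Mat_{n_2}\mid XA_i=B_iY\text{ for all }i\}.\]
We write $A\approx B$ if $A$ and $B$ are isomorphic over $\Kb$. Let $\rho$ be as in Theorem~\ref{th:forms}, and let $A,B$ be tuples over $K$ with $n_1,n_2\leq N$. Note that $\Hom(h\cdot A,h\cdot B)=\Hom(A,B)$. Put
\begin{equation}\label{eq:ZH}
Z=\{h\in\GL_g\mid h\cdot B\approx A\},\qquad H=\{h\in\GL_g\mid h\cdot B\approx B\}.
\end{equation}
Then $H$ is a subgroup, and $Z$ is empty or a left coset of $H$.

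\begin{proposition}\label{prop:locus}
The sets $Z$ and $H$ are closed. If $q$ is large, one can efficiently compute equations for them over $K$, of small degree.
\end{proposition}

\begin{proof}
Compute $E=\End(A)$ and its radical $J$ \cite{Ronyai}, and put $s=\dim E/J$. As $K$ is perfect, the radical commutes with extension to $\Kb$. If the corresponding dimension for $B$ differs from $s$, then $Z$ is empty; so assume that they agree.

Choose a linear form $\lambda$ on $E/J$ such that $(x,y)\mapsto\lambda(xy)$ is nondegenerate. The Gram determinant is a polynomial of degree $s$ in $\lambda$, and it is nonzero because over $\Kb$ a sum of matrix traces will do. So a random $\lambda$ works with probability at least $1/2$, and the choice can be checked.

Let $h\in\GL_g$ and $C=h\cdot B$. Over $\Kb$ write $A\approx\bigoplus M_j^{a_j}$ and $C\approx\bigoplus M_j^{c_j}$, with pairwise nonisomorphic indecomposables $M_j$. Since $\End(C)=\End(B)$, we have $\sum a_j^2=s=\sum c_j^2$. Consider the pairing
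\[\beta_h:\Hom(C,A)\times\Hom(A,C)\to\Kb,\qquad(\psi,\phi)\mapsto\lambda(\psi\phi).\]
As $\Hom(C,A)$ is a left $E$-module, $\phi$ lies in the right kernel of $\beta_h$ if and only if $\psi\phi\in J$ for all $\psi$. This kernel is therefore the radical $\mathrm{rad}(A,C)$ of the module category, which has codimension $\sum a_jc_j$; see \cite[\S~V.7]{ARS}. Hence
\[\rk\beta_h=\sum a_jc_j=s-\tfrac12\sum(a_j-c_j)^2.\]
So $h\in Z$ if and only if $\rk\beta_h\geq s$.

Let $\Phi(h)$ and $\Phi'(h)$ be the matrices of the linear systems on $\Mat_{n_1}\times\Mat_{n_2}$ that define $\Hom(A,C)$ and $\Hom(C,A)$, respectively. Their entries are polynomials of degree at most $N$ on $\GL_g$. View $\lambda$ as a form on $E$, extend it linearly to $\Mat_{n_1}\times\Mat_{n_2}$, and let $\Xi$ be the Gram matrix of $(\psi,\phi)\mapsto\lambda(\psi\phi)$ on that space. Row and column operations show that
\[\Theta(h)=\begin{pmatrix}\Xi&\Phi'(h)^\tp\\\Phi(h)&0\end{pmatrix}\quad\text{has rank}\quad\rk\Phi(h)+\rk\Phi'(h)+\rk\beta_h.\]
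Put $r=n_1^2+n_2^2-\dim E$. If $h\in Z$, then $\Phi(h)$ and $\Phi'(h)$ both have rank $r$. It follows that
\begin{equation}\label{eq:locus}
Z=\{h\in\GL_g\mid\rk\Phi(h)\leq r,\ \rk\Phi'(h)\leq r,\ \rk\Theta(h)\geq2r+s\}.
\end{equation}
By Lemma~\ref{lem:rank}, this presents $Z$ as a difference of two given closed sets. The case $A=B$ does the same for $H$. A locally closed subgroup is closed, so $H$ and $Z$ are closed. Lemma~\ref{lem:elim}, with $\pi$ the identity, now provides their equations.
\end{proof}

\subsection{Congruence over the algebraic closure}
For the rest of this section $q$ is odd and the matrices are square. Put
\[B^\sharp=(B_1,\dots,B_m,B_1^\tp,\dots,B_m^\tp),\qquad I=\{P\in\GL_n\mid PB_iP^\tp=B_i\text{ for all }i\}.\]
The following lemma is well known; cf.\ \cite{BW,IQ}.

\begin{lemma}\label{lem:congr}
\begin{enumerate}
\item[$(1)$] The tuples $A$ and $B$ are congruent over $\Kb$ if and only if $A^\sharp\approx B^\sharp$.
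\item[$(2)$] The group $I/I^\circ$ is an elementary abelian $2$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$: One implication is clear. If $A^\sharp\approx B^\sharp$, then there are invertible $X,Y$ with $A_i=XB_iY^\tp=YB_iX^\tp$ for all $i$. The matrix $S=Y^{-1}X$ satisfies $SB_i=B_iS^\tp$. It has a square root $Q$ that is a polynomial in $S$. Then $QB_i=B_iQ^\tp$, and so $A_i=YQ^2B_iY^\tp=(YQ)B_i(YQ)^\tp$.

$(2)$: Let $E$ be the set of pairs $(X,X')$ of matrices over $\Kb$ with $XB_i=B_iX'^\tp$ and $X'B_i=B_iX^\tp$ for all $i$. It is an algebra under $(X,X')(Y,Y')=(XY,Y'X')$, with involution $(X,X')^*=(X',X)$. The map $P\mapsto(P,P^{-1})$ identifies $I$ with $\mathrm U(E)=\{x\in E\mid xx^*=1\}$.

Let $J$ be the radical of $E$. The map $\mathrm U(E)\to\mathrm U(E/J)$ is onto: if $xx^*=1+j$ with $j\in J$, then $(1+j)^{-1/2}x\in\mathrm U(E)$. Its kernel is the image of the vector space $\{j\in J\mid j^*=-j\}$ under $j\mapsto(1-j)(1+j)^{-1}$, and so is connected. Finally, $\mathrm U(E/J)$ is a product of general linear, symplectic, and orthogonal groups.
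\end{proof}

\subsection{Congruence over the finite field}
We now let $Z$ and $H$ be the sets \eqref{eq:ZH} for $A^\sharp$, $B^\sharp$, and $\rho\oplus\rho$. By Lemma~\ref{lem:congr}(1), the set $Z$ consists of those $h$ for which \eqref{eq:main} has a solution $P$ over $\Kb$. The homomorphism in the next proposition is the usual connecting map attached to Lang's theorem.

\begin{proposition}\label{prop:delta}
There are an elementary abelian $2$-group $M$ and a homomorphism $\delta:H^\circ(K)\to M$ such that the following hold:
\begin{enumerate}
\item[$(1)$] if $\delta(h)=1$, then $h\cdot B$ is congruent to $B$ over $K$;
\item[$(2)$] $\delta(T(K))=M$ for every maximal torus $T$ of $H^\circ$ defined over $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma\leq\GL_n\times\GL_g$ be the group of pairs $(P,h)$ with $P(h\cdot B)_iP^\tp=B_i$ for all $i$. By Lemma~\ref{lem:congr}(1), the projection $\pi:\Gamma\to H$ is onto, with kernel $I$. Hence $\pi$ induces a surjection from $\widetilde H=\Gamma^\circ/I^\circ$ onto $H^\circ$, with kernel $\mu=(I\cap\Gamma^\circ)/I^\circ$. By Lemma~\ref{lem:congr}(2), $\mu$ is an elementary abelian $2$-group. Being finite and normal in the connected group $\widetilde H$, it is central.

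Put $M=\mu/\{y^{-1}\sigma(y)\mid y\in\mu\}$. For $h\in H^\circ(K)$, choose a preimage $x\in\widetilde H$ and let $\delta(h)$ be the class of $x^{-1}\sigma(x)\in\mu$. Since $\mu$ is central, $\delta$ is a well-defined homomorphism.

$(1)$: If $\delta(h)=1$, then $h$ has a preimage $x\in\Gamma^\circ$ with $x^{-1}\sigma(x)\in I^\circ$. By Lang's theorem, $x^{-1}\sigma(x)=y\sigma(y)^{-1}$ for some $y\in I^\circ$. Then $xy$ is a $K$-point of $\Gamma$ lying over $h$.

$(2)$: The torus $T$ is the image of a maximal torus $\widetilde T$ of $\widetilde H$. As $q$ is odd, the elements of $\mu$ are semisimple. Being also central, they lie in every maximal torus. So $\widetilde T$ is the full preimage of $T$, and in particular it is $\sigma$-stable. By Lang's theorem, each element of $\mu$ equals $x^{-1}\sigma(x)$ for some $x\in\widetilde T$. The image of such an $x$ lies in $T(K)$.
\end{proof}

\section{Proofs of the main results and their corollaries}\label{sec:pfs}

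\subsection{Forms and tensors}
For $q$ odd we use two known Las Vegas algorithms, both polynomial in $n$, $m$, and $\log q$. The first decides whether two tuples of square matrices are congruent over $K$, and if so finds a congruence \cite{IQ}. The second determines the structure, and so the order, of the isometry group of a Hermitian bilinear map \cite{BW}. Applied to the symmetric and skew-symmetric parts of the $B_i$, it gives $|I(K)|$.

\begin{proof}[Proof of Theorem~\ref{th:forms}]
Let $Z^+$ be the set of $h\in\GL_g(K)$ such that $h\cdot B$ is congruent to $A$ over $K$. The number of solutions of \eqref{eq:main} is $|Z^+|\,|I(K)|$. We can test whether a given $h$ lies in $Z^+$ and, if it does, find a corresponding $P$. If $q$ is not large, then $|\GL_g(K)|$ is small and we test every $h$.

Assume that $q$ is large. Compute $Z$ and $H$ by Proposition~\ref{prop:locus}, the points $z_1,\dots,z_a$ by Proposition~\ref{prop:reps}, and $t_1,\dots,t_k$ and $|H^\circ(K)|$ by Proposition~\ref{prop:torus}. For $\varepsilon\in\{0,1\}^k$ put $t^\varepsilon=t_1^{\varepsilon_1}\cdots t_k^{\varepsilon_k}$. Test each of the $2^ka$ elements $z_it^\varepsilon$ for membership in $Z^+$, and let $\nu$ be the number of pairs $(i,\varepsilon)$ that pass.

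We have $Z^+\subseteq Z(K)$. The actions of $\GL_n$ and $\GL_g$ commute, so by Proposition~\ref{prop:delta}(1) the set $Z^+$ is a union of left cosets of $\ker\delta$. As $M$ is a $2$-group, Proposition~\ref{prop:delta}(2) shows that the $\delta(t_j)$ generate $M$. Thus $\varepsilon\mapsto\delta(t^\varepsilon)$ is a surjective homomorphism $(\Z/2\Z)^k\to M$. Each left coset of $\ker\delta$ in $Z(K)$ therefore contains $z_it^\varepsilon$ for exactly $2^k/|M|$ pairs $(i,\varepsilon)$, and it has $|H^\circ(K)|/|M|$ elements. Consequently
\[|Z^+|=2^{-k}\,\nu\,|H^\circ(K)|.\]
In particular, if $Z^+$ is nonempty, then we have found one of its elements. Neither $\delta$ nor $M$ needs to be computed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tensors}]
Slice the tensors into $g$-tuples of $n_1\times n_2$ matrices, take $\rho=\mathrm{id}$, and define $Z$ by \eqref{eq:ZH}.

$(1)$: By the Noether--Deuring theorem, quiver representations over $K$ that are isomorphic over $\Kb$ are isomorphic over $K$. So the tensors lie in the same orbit if and only if $Z(K)\neq\emptyset$. For a given $h\in\GL_g(K)$, the polynomial-time module isomorphism algorithm of \cite{BL} decides whether $h\in Z$ and supplies the other two matrices. If $q$ is not large, test every $h$. Otherwise apply Propositions~\ref{prop:locus} and~\ref{prop:reps}.

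$(2)$: We must decide whether $Z$ is nonempty. The derivation of \eqref{eq:locus} is valid in characteristic $0$. There the radical of a matrix algebra is the kernel of its trace form, and we may take $\lambda$ to be the trace. Lemma~\ref{lem:rank} and the emptiness test of Lemma~\ref{lem:elim} involve only a symbolic characteristic polynomial and linear algebra. These computations are deterministic, and the numbers occurring in them have bit length at most a small multiple of $L^{O(1)}$.
\end{proof}

\subsection{Rings}
We first describe the automorphisms of a finite abelian $p$-group $R$ by linear data. Let $a_1,\dots,a_n$ be a basis of $R$, with orders $p^{e_1},\dots,p^{e_n}$, and let $e=\max e_i$. Put $V=R/pR$ and $\Omega=\{a\in R\mid pa=0\}$, and let
\[L_k=\{(a+pR,\ p^{k-1}a)\mid a\in R,\ p^ka=0\}\leq V\oplus\Omega\qquad(1\leq k\leq e).\]

\begin{lemma}\label{lem:abelian}
A pair $(\alpha_V,\alpha_\Omega)\in\GL(V)\times\GL(\Omega)$ is induced by an automorphism of $R$ if and only if it preserves every $L_k$. In that case it is induced by exactly $\prod_{i,j}p^{\min(e_i,e_j)-1}$ automorphisms, and one of them can be found in polynomial time.
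\end{lemma}

\begin{proof}
Let $v_i=a_i+pR$ and $s_i=p^{e_i-1}a_i$. The space $L_k$ is spanned by the $(v_i,0)$ with $e_i<k$, the $(v_i,s_i)$ with $e_i=k$, and the $(0,s_i)$ with $e_i>k$. Hence a pair preserves every $L_k$ if and only if it has the form
\[v_i\mapsto\sum_{j:\,e_j\leq e_i}c_{ij}v_j,\qquad s_i\mapsto\sum_{j:\,e_j\geq e_i}c_{ij}s_j\]
for a single matrix $(c_{ij})$ over $\F_p$. The endomorphisms of $R$ are the maps
\[a_i\mapsto\sum_jc_{ij}\,p^{\max(0,e_j-e_i)}a_j,\qquad c_{ij}\in\Z/p^{\min(e_i,e_j)}\Z.\]
Such a map induces the pair displayed above, with the $c_{ij}$ reduced modulo $p$. It is invertible if and only if it is invertible on $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
We may assume that $R$ and $R'$ have the same additive type, that $pR'^2=0$, and that $W=R^2$ and $W'=R'^2$ have the same dimension, which we call $g$. Define $V$, $\Omega$, and $L_k$ as above. For $K$-algebras we have $V=\Omega=R$, the space $L_1$ is the diagonal, and the $K$-linear version of Lemma~\ref{lem:abelian} is trivial.

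Since $pW=0$, multiplication induces a bilinear map $V\times V\to W\leq\Omega$. Call a pair of linear isomorphisms $\alpha_V:V\to V'$ and $\alpha_\Omega:\Omega\to\Omega'$ \emph{admissible} if it maps each $L_k$ to $L_k'$ and satisfies $\alpha_\Omega(xy)=\alpha_V(x)\alpha_V(y)$. An additive isomorphism $R\to R'$ is multiplicative if and only if the pair it induces is admissible. By Lemma~\ref{lem:abelian}, it suffices to count the admissible pairs and to find one.

Let $w_1,\dots,w_g:W\to K$ be the coordinates with respect to a basis, and put
\[Y=K\oplus W\oplus V\oplus\Omega\oplus L_1\oplus\dots\oplus L_e.\]
We equip $Y$ with the following data, each extended by zero on the remaining summands.
\begin{itemize}
\item Endomorphisms: the identity, the projections onto the summands, the inclusion $W\to\Omega$, the projections $L_k\to V$ and $L_k\to\Omega$, and the maps $w_1,\dots,w_g$.
\item Bilinear forms: the multiplication of $K$, and the forms $b_i(x,y)=w_i(xy)$ on $V$.
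\end{itemize}
Let $h\in\GL_g$ act in the natural way on the tuples $(w_i)$ and $(b_i)$, and trivially on the other data. Define $Y'$ in the same way.

Consider the pairs $(\alpha,h)$ such that $\alpha:Y\to Y'$ is a linear isomorphism carrying the data of $Y$, transformed by $h$, to the data of $Y'$. Such an $\alpha$ preserves the summands and acts on $K$ as $\pm1$. With $(\alpha,h)$ also $(-\alpha,h)$ is such a pair, so exactly half of the pairs have sign $+1$. For these, $\alpha_W$ and the maps on the $L_k$ are restrictions of $\alpha_V\oplus\alpha_\Omega$. The condition on the $w_i$ says that $h$ is the matrix of $\alpha_W$. The condition on the $b_i$ then says that $\alpha_\Omega(xy)=\alpha_V(x)\alpha_V(y)$. So the pairs $(\alpha,h)$ with sign $+1$ correspond bijectively to the admissible pairs.

It remains to express the data by bilinear forms. On $Y\oplus Y^*$, encode an endomorphism $\theta$ by the form $((y,f),(y',f'))\mapsto f'(\theta y)$, and a form $b$ by $((y,f),(y',f'))\mapsto b(y,y')$. The form encoding the identity has left radical $Y^*$ and right radical $Y$. Its isometries are therefore the maps $\alpha\oplus(\alpha^*)^{-1}$. Such a map respects the other forms if and only if $\alpha$ respects the data. We have arrived at an instance of Theorem~\ref{th:forms} with $\rho(h)=\mathrm{diag}(h,h,1,\dots,1)$ and with $N$ polynomial in $\log|R|$. If $g=0$, it is a single congruence problem.
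\end{proof}

\subsection{Groups}

\begin{proof}[Proof of Theorem~\ref{th:groups}]
Let $G$ be a $p$-group of class at most $2$, with $p$ odd. By the Baer correspondence \cite{Baer}, the addition $x+y=xy[x,y]^{-1/2}$ and the group commutator make $G$ a Lie ring $R$. Isomorphisms of the groups are the same maps as isomorphisms of the Lie rings. The power relations of Section~\ref{sub:genus} present the additive group of $R$, so a Smith normal form gives an additive basis and structure constants in polynomial time. As $R^2=G'$, case $(a)$ follows from Corollary~\ref{cor:rings}.

Consider case $(b)$. Linear algebra and polynomial factorization give the commutator maps and centroids of both groups, and show whether $G_2$ also satisfies $(b)$. We may assume that it does and that $|G_1|=|G_2|$. Let $b:V\times V\to W$ and $b':V'\times V'\to W'$ be the two commutator maps. A \emph{pseudo-isometry} $b\to b'$ is a pair of $\F_p$-linear isomorphisms $\alpha_V:V\to V'$ and $\alpha_W:W\to W'$ with $b'(\alpha_Vu,\alpha_Vv)=\alpha_Wb(u,v)$.

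The Lie ring of $G_1$ is an $\F_p$-algebra $V\oplus\mathrm Z(G_1)$ with $W\leq\mathrm Z(G_1)$. Put $d=\dim\mathrm Z(G_1)/W$. An isomorphism $G_1\to G_2$ amounts to a pseudo-isometry, an extension of $\alpha_W$ to an isomorphism of the centres, and an arbitrary linear map $V\to\mathrm Z(G_2)$. Hence $G_1\cong G_2$ if and only if there is a pseudo-isometry $b\to b'$. Writing $\Psi(b)$ for the group of pseudo-isometries $b\to b$, we also obtain
\[|\Aut(G_1)|=|\Psi(b)|\cdot|\GL_d(\F_p)|\cdot p^{\,d\dim W+\dim V\dim\mathrm Z(G_1)}.\]

Write the centroid of $G_1$ as a product of fields $K_1\times\dots\times K_s$. Its idempotents decompose $b$ as a direct sum of $K_i$-bilinear maps $b_i:V_i\times V_i\to W_i$, with $\dim_{K_i}W_i\leq g$. Decompose $b'$ in the same way. A pseudo-isometry conjugates one centroid onto the other, and so matches up their primitive idempotents. It is therefore a direct sum of pseudo-isometries $b_i\to b'_{\tau(i)}$, for a bijection $\tau$, each of them semilinear with respect to a unique field isomorphism $K_i\to K'_{\tau(i)}$. Conversely, every such direct sum is a pseudo-isometry.

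For each pair of summands there are at most $\log_p|G_1|$ field isomorphisms, and they are found by factoring a polynomial. Fix one of them and apply it to the structure constants. The corresponding semilinear pseudo-isometries then become the solutions of \eqref{eq:main} with $\rho=\mathrm{id}$, which Theorem~\ref{th:forms} counts and finds. We can thus sort the summands of $b$ and $b'$ into pseudo-isometry classes and compute each $|\Psi(b_i)|$.

A pseudo-isometry $b\to b'$ exists if and only if every class occurs equally often in $b$ and in $b'$, and we then assemble one from the summands. Finally, $|\Psi(b)|$ is the product of the numbers $m!\,|\Psi(b_i)|^m$, where $b_i$ runs over representatives of the classes and $m$ is the multiplicity in $b$ of the class of $b_i$.
\end{proof}

\end{document}
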